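\documentclass{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{defn}{Definition}
\newtheorem{fact}{Fact}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}{Question}

\newcommand{\up}{\upharpoonright}
\newcommand{\ra}{\rightarrow}
\newcommand{\msa}{\mathscr{A}}
\newcommand{\msb}{\mathscr{B}}
\newcommand{\msd}{\mathscr{D}}
\newcommand{\pp}{\mathcal{P}}
\newcommand{\MA}{\mathrm{MA}_{\omega_1}}
\newcommand{\PR}{\mathrm{Pr}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ran}{ran}

\begin{document}

\title{Constructing strong colorings and S-spaces from a tower}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a coloring witnessing $\PR_0(\omega_1,\omega_1,\omega)$ from an
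arbitrary unfilled tower of length $\omega_1$. This answers a question of
Todorcevic. Consequently, strong S-spaces and strong L-spaces exist whenever
Martin's axiom for $\omega_1$ dense sets fails for some $\sigma$-centered poset.
In particular, they exist if $2^\omega<2^{\omega_1}$ and after forcing with any
Suslin tree. Under the P-ideal dichotomy, the non-existence of S-spaces is
equivalent to $\mathfrak{p}>\omega_1$.
\end{abstract}

\maketitle

\section{Introduction}

Martin's axiom grew out of the consistency proof for Suslin's hypothesis
\cite{ST}. Most of its applications need only a restriction of it. For a property
$\Psi$ of ccc posets, $\MA(\Psi)$ says that
\begin{itemize}
\item any $\omega_1$ dense subsets of a poset with property $\Psi$ are met by a
single filter.
\end{itemize}
These restrictions form a hierarchy (see \cite[Figure 2]{Peng1}). Near its top is
the restriction to \emph{powerfully ccc} posets, those whose finite powers are all
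ccc. Peng \cite{Peng1} proved that this restriction is strictly weaker than
Martin's axiom. Near its bottom is the restriction to $\sigma$-centered posets,
for which Bell \cite{Bell} and Rothberger \cite{Rothberger} give
\[
\MA(\sigma\text{-centered})\iff\mathfrak{p}>\omega_1\iff\mathfrak{t}>\omega_1 .
\]

Peng's iteration is built around a strong coloring in the sense of Galvin
\cite{Galvin} and Shelah \cite{Shelah}. For $2\leq\kappa\leq\omega_1$,
$\PR_0(\omega_1,\kappa,\omega)$ says that some $\pi:[\omega_1]^2\ra\kappa$ has
the following property.
\begin{itemize}
\item For every $1\leq n<\omega$, every uncountable pairwise disjoint
$\msa\subseteq[\omega_1]^n$ and every $h:n\times n\ra\kappa$, there are $a<b$ in
$\msa$ with $\pi(a(i),b(j))=h(i,j)$ for all $i,j<n$.
\end{itemize}
Asking this only for constant $h$ gives $\PR_1(\omega_1,\kappa,\omega)$.

If $n$ is bounded in advance, then colorings of the second kind exist in ZFC
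\cite{PW18}. Without a bound, even $\PR_1(\omega_1,2,\omega)$ is refuted by
$\MA$(powerfully ccc). One would like to know which failures of Martin's axiom
produce a strong coloring. Todorcevic \cite{T89} obtained
$\PR_0(\omega_1,\omega,\omega)$ from $\mathfrak{b}=\omega_1$. Recall that
$\mathfrak{t}\leq\mathfrak{b}$. The next question is implicit in \cite[1.5]{T89}
and is stated in \cite[Question 3]{PW22}.

\begin{question}[\cite{T89}]\label{q1}
Does $\PR_0(\omega_1,\omega,\omega)$ follow from $\mathfrak{t}=\omega_1$?
\end{question}

Question \ref{q1} has a well-known topological counterpart. An \emph{S-space} is
a regular, hereditarily separable, non-Lindel\"of space. An \emph{L-space} is a
regular, hereditarily Lindel\"of, non-separable space. Either is \emph{strong} if
all its finite powers are of the same kind. Todorcevic proved that the P-ideal
dichotomy (PID) together with $\mathfrak{p}>\omega_1$ rules out S-spaces (see
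\cite{T11}), while $\mathfrak{b}=\omega_1$ produces one \cite{T89}. Closing the
gap between these results is part of the program of reducing consequences of the
proper forcing axiom, over PID, to inequalities between cardinal invariants
(see \cite{T11}, \cite{RT}).

\begin{question}\label{q2}
Is there an S-space if $\mathfrak{p}=\omega_1$? Is there one if {\rm PID} is
assumed in addition?
\end{question}

The usual candidates for negative answers are the models of
$\mathrm{PFA}(S)[S]$ and $\MA(S)[S]$. They are obtained by forcing with a coherent
Suslin tree $S$ over a model of the forcing axiom for the proper, respectively
ccc, posets that preserve $S$ (see \cite{LT}, \cite{Yorioka}). All of them satisfy
$\mathfrak{t}=\omega_1$, and they keep many consequences of forcing axioms. Peng
and Wu \cite{PW22} built a particular model of $\MA(S)[S]$ in which
$\PR_0(\omega_1,\omega,\omega)$ holds. Peng \cite{Peng3} obtained
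$\PR_1(\omega_1,2,\omega)$ in such models from a thin Kurepa family, and asked
whether $\mathrm{PFA}(S)[S]$ refutes $\PR_1(\omega_1,2,\omega)$.

We show that Questions \ref{q1} and \ref{q2} have positive answers in ZFC. The
coloring we obtain has $\omega_1$ colors and works for two different families.

\begin{thm}\label{main}
Assume $\mathfrak{t}=\omega_1$. Then there is $\pi:[\omega_1]^2\ra\omega_1$ with
the following property. For all $1\leq n,l<\omega$, all uncountable pairwise
disjoint $\msa\subseteq[\omega_1]^n$ and $\msb\subseteq[\omega_1]^l$, and all
$h:n\times l\ra\omega_1$, there are $a\in\msa$ and $b\in\msb$ such that $a<b$ and
\[
\pi(a(i),b(j))=h(i,j)\quad\text{for all }i<n,\ j<l.
\]
In particular, $\PR_0(\omega_1,\omega_1,\omega)$ holds.
\end{thm}

So the non-existence of strong colorings, which is a purely Ramsey-theoretic
statement, implies a forcing axiom:
\[
\MA(\text{powerfully ccc})\ \Longrightarrow\ \neg\PR_0(\omega_1,2,\omega)
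\ \Longrightarrow\ \MA(\sigma\text{-centered}).
\]
The same is true of the non-existence of S-spaces.

\begin{thm}\label{spaces}
If $\mathfrak{p}=\omega_1$, then there are a strong S-space and a strong L-space.
In particular, if there are no S-spaces, then $\MA(\sigma\text{-centered})$ holds.
\end{thm}

\begin{thm}\label{pid}
Assume {\rm PID}. The following statements are equivalent.
\begin{enumerate}
\item $\mathfrak{p}>\omega_1$.
\item There are no S-spaces.
\item There are no strong S-spaces.
\item $\PR_0(\omega_1,2,\omega)$ fails.
\item $\PR_0(\omega_1,\omega_1,\omega)$ fails.
\end{enumerate}
\end{thm}

It also follows that $\PR_0(\omega_1,\omega_1,\omega)$ holds and S-spaces exist
in every model of $\mathrm{PFA}(S)[S]$ and in every model of
$2^\omega<2^{\omega_1}$ (Corollary \ref{models}).

The difficulty in Theorem \ref{main} is that a single pair $(a(i),b(j))$ does not
know the tuples it comes from. We attach to each pair an integer which is larger
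than a prescribed bound on all of $a\times b$, and which nevertheless stays
bounded as $a$ varies over a rich set. A finite-to-one function on pairs has only
the first property. The splitting level of two reals has only the second, since
it is small off the diagonal. The integer that we use is defined by recursion.
Its earlier values are used to read entries of the tower, and these entries
determine its later values. This recursion (Definition \ref{def index}) is the
new ingredient.

Several other ingredients are borrowed. Peng \cite{Peng2} reads a tower at places
given by a fixed coherent function on pairs, in his proof that
$\mathfrak{t}>\omega_1$ if all ccc posets have property $K_3$. The step from a
pair $\alpha<\beta$ to an ordinal between them in Definition \ref{def c} follows
Todorcevic's square-bracket operation \cite{T87}. The colors come from Moore's
oscillation theorem and his use of Kronecker's theorem \cite{Moore}.

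Section 2 fixes notation and states Moore's theorem. Section 3 defines the index
of a pair and proves its two properties. Section 4 extracts a sequence of
independent colorings from the oscillation map. These are combined in Section 5 to
prove Theorem \ref{main}. Section 6 contains the applications.

\section{Preliminary}

For a set $x$ of ordinals, $x(i)$ is its $i$th element in increasing order,
counting from $0$. Thus $t(m)\geq m$ for $t\in[\omega]^\omega$ and $m<\omega$.
For a function $c$ on $[\omega_1]^2$, the notation $c(\alpha,\beta)$ presupposes
$\alpha<\beta$.

\begin{defn}
\begin{enumerate}
\item[(i)] For non-empty finite $a,b\subseteq\omega_1$, $a<b$ means
$\max a<\min b$.
\item[(ii)] A \emph{family} is an uncountable $\msa\subseteq[\omega_1]^n$, where
$1\leq n<\omega$, which is linearly ordered by $<$.
\item[(iii)] A \emph{tower} is a sequence $\langle t_\alpha:\alpha<\omega_1\rangle$
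of infinite subsets of $\omega$ such that $t_\beta\setminus t_\alpha$ is finite
whenever $\alpha<\beta$. It is \emph{unfilled} if for every infinite
$X\subseteq\omega$, some $X\setminus t_\alpha$ is infinite.
\end{enumerate}
\end{defn}

Every uncountable pairwise disjoint subset of $[\omega_1]^n$ contains a family.
So it is enough to prove Theorem \ref{main} for families.

The equality $\mathfrak{t}=\omega_1$ means that an unfilled tower exists. Until
the end of Section 5, fix an unfilled tower
$\langle t_\alpha:\alpha<\omega_1\rangle$. If $X\setminus t_\alpha$ is infinite,
then so is $X\setminus t_\eta$ for every $\eta\geq\alpha$. Taking a supremum of
countably many ordinals, we get the following.

\begin{fact}\label{fact}
For every countable $\mathcal{X}\subseteq[\omega]^\omega$, there is
$\eta<\omega_1$ such that $X\not\subseteq t_\eta$ for all $X\in\mathcal{X}$.
\end{fact}

We need a coherent decomposition of the countable ordinals into finite sets, of
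the kind given by the function $\rho$ of \cite{T87}, which is adapted to the
tower.

\begin{lem}\label{lem F}
There are finite sets $F_k(\beta)$, for $k<\omega$ and $\beta<\omega_1$, such that
\begin{itemize}
\item[(F1)] $\beta\in F_0(\beta)\subseteq F_1(\beta)\subseteq\cdots$ and
$\bigcup_{k<\omega}F_k(\beta)=\beta+1$;
\item[(F2)] if $\xi\in F_k(\beta)$, then $F_k(\xi)=F_k(\beta)\cap(\xi+1)$;
\item[(F3)] if $\xi\in F_k(\beta)$, then $t_\beta\setminus k\subseteq t_\xi$.
\end{itemize}
\end{lem}

\begin{proof}
We use recursion on $\beta$, starting with $F_k(0)=\{0\}$. Given $\beta>0$, take
$\beta_0\leq\beta_1\leq\cdots<\beta$ such that every $\xi<\beta$ is at most some
$\beta_i$. Take integers $k_0<k_1<\cdots$ with
\[
t_\beta\setminus k_i\subseteq t_{\beta_i}\quad\text{and}\quad
\beta_i\in F_{k_{i+1}}(\beta_{i+1}).
\]
Let $F_k(\beta)=\{\beta\}$ for $k<k_0$, and let
$F_k(\beta)=F_k(\beta_i)\cup\{\beta\}$ for $k_i\leq k<k_{i+1}$.

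Then (F2) and (F3) pass from the ordinals $\beta_i$ to $\beta$. The sets
$F_k(\beta)$ increase with $k$, because
$F_{k_{i+1}}(\beta_i)\subseteq F_{k_{i+1}}(\beta_{i+1})$ by (F2). Finally, for
$k\geq k_i$ we have $\beta_i\in F_k(\beta)$ and so
$F_k(\beta_i)\subseteq F_k(\beta)$. This gives (F1).
\end{proof}

Fix such sets $F_k(\beta)$.

We now recall Moore's oscillation map. Fix cofinal sets $C_\beta\subseteq\beta$,
for $0<\beta<\omega_1$, such that $0\in C_\beta$ and $C_\beta\cap\alpha$ is finite
for $\alpha<\beta$. The \emph{walk} from $\beta$ to $\alpha\leq\beta$ is the
sequence $\beta=\beta_0>\cdots>\beta_l=\alpha$ given by
$\beta_{i+1}=\min(C_{\beta_i}\setminus\alpha)$. For $\alpha<\beta$, let
\[
e_\beta(\alpha)=\max_{i<l}|C_{\beta_i}\cap\alpha|,\qquad
L(\alpha,\beta)=\Big\{\max\bigcup_{j\leq i}(C_{\beta_j}\cap\alpha):i<l\Big\},
\]
with $L(0,\beta)=\emptyset$. The functions $e_\beta$ are coherent \cite{T87}: for
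$\delta\leq\beta$, $e_\beta\up\delta$ differs from $e_\delta$ at finitely many
places. The number $\osc(\alpha,\beta)$ counts the pairs $\xi<\xi'$ of consecutive
elements of $L(\alpha,\beta)$ with $e_\alpha(\xi)\leq e_\beta(\xi)$ and
$e_\alpha(\xi')>e_\beta(\xi')$.

Only the next two properties of $\osc$ will be used. Both are theorems of ZFC.

\begin{thm}[{\cite[Theorem 4.3]{Moore}}]\label{moore}
Suppose $\msa\subseteq[\omega_1]^n$ and $\msb\subseteq[\omega_1]^l$ are families
and $1\leq m^*<\omega$. Then there are $a\in\msa$ and $b_m\in\msb$, for $m<m^*$,
such that $a<b_m$ and
\[
\osc(a(i),b_m(j))=\osc(a(i),b_0(j))+m
\]
for all $m<m^*$, $i<n$ and $j<l$.
\end{thm}

The second property is also known. We include its short proof.

\begin{lem}\label{lem countable}
For every limit ordinal $\delta<\omega_1$, the set
$\{\osc(\cdot,\beta)\up\delta:\delta\leq\beta<\omega_1\}$ is countable.
\end{lem}

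\begin{proof}
Let $\beta=\beta_0>\cdots>\beta_l=\delta$ be the walk from $\beta$ to $\delta$.
For $\alpha<\delta$, the walk from $\beta$ to $\alpha$ follows it up to the first
$i\leq l$ with $C_{\beta_i}\cap[\alpha,\delta)\neq\emptyset$. It then continues as
the walk from $\min(C_{\beta_i}\cap[\alpha,\delta))$ to $\alpha$. So the function
$L(\cdot,\beta)\up\delta$ is determined by
$\langle C_{\beta_i}\cap\delta:i<l\rangle$, which is a finite sequence of finite
subsets of $\delta$. By coherence, there are also only countably many
possibilities for $e_\beta\up\delta$. These two objects determine
$\osc(\cdot,\beta)\up\delta$.
\end{proof}

\section{The index of a pair}

\begin{defn}\label{def index}
We define the \emph{index} $\ind(\alpha,\beta)<\omega$ for
$\alpha<\beta<\omega_1$ by recursion on $\beta$.
\begin{enumerate}
\item[(i)] A finite set $E\subseteq\omega_1$ \emph{catches} $\alpha$ if either
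$\alpha\in E$, or there are $\xi,\eta\in E$ such that $\alpha<\xi$ and
\[
t_\alpha(\ind(\alpha,\xi))\notin t_\eta .
\]
\item[(ii)] $\ind(\alpha,\beta)$ is the least $k$ such that
$F_k(\beta)\cap\beta$ catches $\alpha$.
\end{enumerate}
\end{defn}

Whether a subset of $\beta$ catches $\alpha$ depends only on the values
$\ind(\alpha,\xi)$ with $\xi<\beta$. Moreover, $\alpha\in F_k(\beta)\cap\beta$ for
large $k$. So the index is well defined. If $E$ catches $\alpha$, then so does
every finite superset of $E$. Hence
\begin{equation}\label{eq index}
\ind(\alpha,\beta)\leq k\iff F_k(\beta)\cap\beta\text{ catches }\alpha .
\tag{$*$}
\end{equation}

The first lemma explains the purpose of the recursion. Once $\alpha$ is caught
below some $\lambda$, its indices at ordinals above $\lambda$ are bounded. So only
finitely many entries of $t_\alpha$ are read there. If these entries agree with
those of a much later member of the tower, then none of them causes an early
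catch.

\begin{lem}\label{lem bound}
Suppose $\alpha<\lambda\leq\gamma<\omega_1$ and $N\leq K<\omega$ satisfy the
following.
\begin{itemize}
\item[(i)] $F_K(\gamma)\cap\lambda$ catches $\alpha$.
\item[(ii)] $F_N(\gamma)\cap\lambda\subseteq\alpha$.
\item[(iii)] $t_\alpha(m)=t_\gamma(m)$ for all $m\leq K$.
\end{itemize}
Then $N<\ind(\alpha,\beta)\leq K$ for every $\beta\in F_N(\gamma)\setminus\lambda$.
\end{lem}

\begin{proof}
Let $\beta\in F_N(\gamma)\setminus\lambda$. By (F1) and (F2),
\[
F_K(\beta)\cap\beta=F_K(\gamma)\cap\beta\supseteq F_K(\gamma)\cap\lambda .
\]
So $\ind(\alpha,\beta)\leq K$ by (i) and \eqref{eq index}.

We prove the lower bound by induction on $\beta\in F_N(\gamma)\setminus\lambda$.
By \eqref{eq index}, we have to show that the set
\[
E=F_N(\beta)\cap\beta=F_N(\gamma)\cap\beta
\]
does not catch $\alpha$. By (ii), $\alpha\notin E$. Now let $\xi,\eta\in E$ with
$\alpha<\xi$, and put $m=\ind(\alpha,\xi)$. By (ii), $\xi\geq\lambda$. Since
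$\xi<\beta$, the induction hypothesis and the upper bound give $N<m\leq K$. Then
(iii) and (F3) give
\[
t_\alpha(m)=t_\gamma(m)\in t_\gamma\setminus N\subseteq t_\eta .
\]
So $E$ does not catch $\alpha$.
\end{proof}

The second lemma says that one finite set catches a somewhere dense collection of
tuples. It is the only place where we use that the tower is unfilled.

\begin{lem}\label{lem catch}
Suppose $\delta<\omega_1$, $n<\omega$ and $\pp$ is a non-empty countable poset.
Suppose $\msd_p$, for $p\in\pp$, are non-empty subsets of $[\delta]^n$ such that
$\msd_q\subseteq\msd_p$ whenever $q\leq p$. Then there are $p\in\pp$ and a finite
$E\subseteq\omega_1$ with the following property.
\begin{itemize}
\item For every $q\leq p$, there is $a\in\msd_q$ such that $E$ catches every
element of $a$.
\end{itemize}
\end{lem}

\begin{proof}
By induction on $i\leq n$, we find $p_i\in\pp$ and a finite $E_i$ such that for
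every $q\leq p_i$, the set
\[
\msd^i_q=\{a\in\msd_q: E_i\text{ catches }a(j)\text{ for all }j<i\}
\]
is non-empty. Then $p=p_n$ and $E=E_n$ work. Let $p_0$ be arbitrary and
$E_0=\emptyset$. Suppose $i<n$ and $p_i,E_i$ are given.

\medskip
\textbf{Case 1.} There are $q\leq p_i$ and $k<\omega$ such that
$\ind(a(i),\delta)\leq k$ for all $a\in\msd^i_q$.

Let $p_{i+1}=q$ and $E_{i+1}=E_i\cup F_k(\delta)$. By \eqref{eq index}, $E_{i+1}$
catches $a(i)$ for all $a\in\msd^i_q$. For $q'\leq q$ we have
$\msd^i_{q'}\subseteq\msd^i_q$, and so
$\msd^{i+1}_{q'}\supseteq\msd^i_{q'}\neq\emptyset$.

\medskip
\textbf{Case 2.} There are no such $q$ and $k$.

Since $t_\alpha(m)\geq m$ for all $\alpha$ and $m$, the set
\[
X_q=\{t_{a(i)}(\ind(a(i),\delta)):a\in\msd^i_q\}
\]
is infinite for every $q\leq p_i$. By Fact \ref{fact}, there is $\eta<\omega_1$
such that $X_q\not\subseteq t_\eta$ for all $q\leq p_i$. Let $p_{i+1}=p_i$ and
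$E_{i+1}=E_i\cup\{\delta,\eta\}$. For every $q\leq p_i$, some $a\in\msd^i_q$
satisfies $t_{a(i)}(\ind(a(i),\delta))\notin t_\eta$. Then $\{\delta,\eta\}$
catches $a(i)$, and so $a\in\msd^{i+1}_q$.
\end{proof}

\section{Independent colorings from the oscillation map}

Lemma \ref{lem bound} places the index in an interval but does not determine it.
We therefore prepare one coloring for each possible value of the index, in such a
way that finitely many of them can be controlled at once. The tower is not used in
this section, and the arguments are those of \cite{Moore}.

Let $\mathbb{T}=\mathbb{R}/\mathbb{Z}$. Fix pairwise disjoint non-empty open sets
$W_m\subseteq\mathbb{T}$ for $m<\omega$. Fix reals $z_{\alpha,k}$, for
$\alpha<\omega_1$ and $k<\omega$, which together with $1$ form a linearly
independent system over $\mathbb{Q}$.

\begin{defn}
For $k<\omega$, define $o_k:[\omega_1]^2\ra\omega$ as follows. If
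$\osc(\alpha,\beta)\cdot z_{\alpha,k}$ lies in $W_m$ modulo $1$, then
$o_k(\alpha,\beta)=m$. If there is no such $m$, then $o_k(\alpha,\beta)=0$.
\end{defn}

\begin{lem}\label{lem kronecker}
Suppose $\msa\subseteq[\omega_1]^n$ and $\msb\subseteq[\omega_1]^l$ are families,
$1\leq K<\omega$, $\phi:K\ra l$ and $\chi:n\ra\omega$. Then there are $a\in\msa$
and $b\in\msb$ such that $a<b$ and
\[
o_k(a(i),b(\phi(k)))=\chi(i)\quad\text{for all }i<n,\ k<K.
\]
\end{lem}

\begin{proof}
Let $W=\prod_{i<n,\,k<K}W_{\chi(i)}$. This is a non-empty open subset of
$\mathbb{T}^{n\times K}$. For $a\in\msa$, let $z_a\in\mathbb{T}^{n\times K}$ be
the point with coordinates $z_{a(i),k}$. By Kronecker's theorem,
$\{mz_a:m<\omega\}$ is dense. So the open sets $W-mz_a$, for $m<\omega$, cover
$\mathbb{T}^{n\times K}$, and finitely many of them suffice. Shrinking $\msa$, we
find $m^*$ such that
\[
\bigcup_{m<m^*}(W-mz_a)=\mathbb{T}^{n\times K}\quad\text{for every }a\in\msa .
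\]

Take $a$ and $b_m$, for $m<m^*$, from Theorem \ref{moore}. Let
$v_m\in\mathbb{T}^{n\times K}$ be the point with coordinates
$\osc(a(i),b_m(\phi(k)))\cdot z_{a(i),k}$. Then $v_m=v_0+mz_a$. So $v_m\in W$ for
some $m<m^*$, and we let $b=b_m$.
\end{proof}

We will use a form of this lemma in which the right-hand side is given first.

\begin{lem}\label{lem reflect}
Suppose $M\prec H(\omega_2)$ is countable and contains
$\langle o_k:k<\omega\rangle$ and a family $\msa\subseteq[\omega_1]^n$. Let
$\delta=M\cap\omega_1$, $K<\omega$, $s:K\ra\omega_1\setminus\delta$ and
$\chi:n\ra\omega$. Then there is $a\in\msa\cap[\delta]^n$ such that
\[
o_k(a(i),s(k))=\chi(i)\quad\text{for all }i<n,\ k<K.
\]
\end{lem}

\begin{proof}
The case $K=0$ holds by elementarity, so let $K\geq1$. Say that $a$ \emph{fits}
$s':K\ra\omega_1$ if $a<\ran(s')$ and $o_k(a(i),s'(k))=\chi(i)$ for all $i<n$ and
$k<K$.

Suppose the conclusion fails. Then for every $\nu<\delta$, the sequence $s$
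witnesses the following statement.
\begin{itemize}
\item[$(1)_\nu$] There is $s':K\ra\omega_1\setminus\nu$ such that no member of
$\msa\cap[\nu]^n$ fits $s'$.
\end{itemize}
By elementarity, $(1)_\nu$ holds for all $\nu<\omega_1$. By recursion on
$\zeta<\omega_1$, choose $\nu_\zeta<\omega_1$, a witness $s_\zeta$ to
$(1)_{\nu_\zeta}$, and $a_\zeta\in\msa$ such that
\[
\bigcup_{\zeta'<\zeta}a_{\zeta'}\subseteq\nu_\zeta\quad\text{and}\quad
\ran(s_\zeta)<a_\zeta .
\]
Put $b_\zeta=\ran(s_\zeta)$. There are an uncountable $\Gamma\subseteq\omega_1$,
$l<\omega$ and $\phi:K\ra l$ such that $|b_\zeta|=l$ and
$s_\zeta(k)=b_\zeta(\phi(k))$ for all $\zeta\in\Gamma$ and $k<K$.

Apply Lemma \ref{lem kronecker} to the families $\{a_\zeta:\zeta\in\Gamma\}$ and
$\{b_\zeta:\zeta\in\Gamma\}$. We get $\zeta',\zeta\in\Gamma$ such that
$a_{\zeta'}$ fits $s_\zeta$. Since $a_{\zeta'}<b_\zeta$, we have $\zeta'<\zeta$.
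So $a_{\zeta'}\subseteq\nu_\zeta$, contrary to the choice of $s_\zeta$.
\end{proof}

\section{The strong coloring}

The index of a pair selects both a coloring $o_k$ and the ordinal at which this
coloring is evaluated.

\begin{defn}\label{def c}
Define $c:[\omega_1]^2\ra\omega$ by
\[
c(\alpha,\beta)=o_k\big(\alpha,\ \min(F_k(\beta)\setminus(\alpha+1))\big),
\quad\text{where }k=\ind(\alpha,\beta).
\]
\end{defn}

\begin{prop}\label{prop c}
Suppose $\msa\subseteq[\omega_1]^n$ and $\msb\subseteq[\omega_1]^l$ are families
and $\chi:n\ra\omega$. Then there are $a\in\msa$ and $b\in\msb$ such that $a<b$
and
\[
c(a(i),b(j))=\chi(i)\quad\text{for all }i<n,\ j<l.
\]
\end{prop}

\begin{proof}
For $a,d\in[\omega_1]^n$ and $K<\omega$, write $a\equiv_K d$ if
$t_{a(i)}(m)=t_{d(i)}(m)$ for all $i<n$ and $m\leq K$. Say that $d$ is
\emph{typical} in $\msa'\subseteq\msa$ if $d\in\msa'$ and
$\{a\in\msa':a\equiv_K d\}$ is uncountable for every $K$. Each relation $\equiv_K$
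has countably many classes. So all but countably many members of $\msa'$ are
typical in $\msa'$.

Take a countable $M\prec H(\omega_2)$ containing $\msa$, $\msb$, the tower, and
the sequences $\langle F_k(\beta):k<\omega,\beta<\omega_1\rangle$ and
$\langle o_k:k<\omega\rangle$. Let $\delta=M\cap\omega_1$. By Lemma
\ref{lem countable}, there is a countable $R\subseteq\omega_1\setminus\delta$ with
the following property.
\begin{enumerate}
\item[(1)] For every $\xi\in\omega_1\setminus\delta$, there is $\xi^*\in R$ such
that $o_k(\alpha,\xi^*)=o_k(\alpha,\xi)$ for all $\alpha<\delta$ and $k<\omega$.
\end{enumerate}

Let $\pp$ consist of all pairs $p=(\msa_p,s_p)$ such that $\msa_p\in M$ is an
uncountable subset of $\msa$ and $s_p\in R^{<\omega}$. Put $q\leq p$ if
$\msa_q\subseteq\msa_p$ and $s_q$ extends $s_p$. For $p\in\pp$, let
\[
\msd_p=\{a\in\msa_p\cap[\delta]^n:\ o_k(a(i),s_p(k))=\chi(i)
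\text{ for all }i<n,\ k<|s_p|\}.
\]
The poset $\pp$ is countable, and $q\leq p$ implies $\msd_q\subseteq\msd_p$. Each
$\msd_p$ is non-empty by Lemma \ref{lem reflect}. So Lemma \ref{lem catch} gives
$p\in\pp$ and a finite $E\subseteq\omega_1$ such that
\begin{enumerate}
\item[(2)] for every $q\leq p$, there is $a\in\msd_q$ all of whose elements are
caught by $E$.
\end{enumerate}
Fix $\lambda<\omega_1$ with $E\cup\{\delta\}\subseteq\lambda$.

We first choose the right-hand tuple $b$. Together with it we choose an auxiliary
tuple $d$ above $b$, which the left-hand tuple will imitate.

\medskip
\textbf{Claim.} There are $b\in\msb$, a tuple $d$ typical in $\msa_p$, and an
integer $N\geq|s_p|$ such that
\[
\lambda\leq\min b,\qquad b<d,\qquad b\cup d\subseteq F_N(\max d),\qquad
F_N(\max d)\cap\lambda\subseteq\delta .
\]

\begin{proof}[Proof of Claim]
For each $\zeta<\omega_1$, pick $b_\zeta\in\msb$ and $d_\zeta$ typical in $\msa_p$
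with $\zeta\leq\min b_\zeta$ and $b_\zeta<d_\zeta$. By (F1) and the
$\Delta$-system lemma, there are $N\geq|s_p|$ and an uncountable
$\Gamma\subseteq\omega_1$ such that
\begin{itemize}
\item $b_\zeta\cup d_\zeta\subseteq F_N(\max d_\zeta)$ for all $\zeta\in\Gamma$;
\item the sets $F_N(\max d_\zeta)$, for $\zeta\in\Gamma$, form a $\Delta$-system
with some root $r$.
\end{itemize}
The parameters of this construction lie in $M$. So we may choose all these objects
in $M$, and then $r\subseteq\delta$. All but countably many $\zeta\in\Gamma$
satisfy $\zeta\geq\lambda$ and $F_N(\max d_\zeta)\cap\lambda=r$. Let $b=b_\zeta$
and $d=d_\zeta$ for such a $\zeta$.
\end{proof}

Fix $b,d,N$ as in the Claim, and write $G_k=F_k(\max d)$. By (F1) and (F2),
\begin{enumerate}
\item[(3)] $F_k(\beta)=G_k\cap(\beta+1)$ for all $\beta\in b\cup d$ and $k\geq N$.
\end{enumerate}
Choose $K\geq N$ and then $\varepsilon<\delta$ such that
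\begin{enumerate}
\item[(4)] $E\subseteq G_K$ and $G_K\cap\delta\subseteq\varepsilon$.
\end{enumerate}
For $N\leq k\leq K$, let $\xi_k=\min(G_k\setminus\delta)$. Note that
$\xi_k\leq\min b$.

Now define $q\leq p$ as follows. Let
\[
\msa_q=\{a\in\msa_p:\ \min a\geq\varepsilon\text{ and }a\equiv_K d\}.
\]
This set is uncountable because $d$ is typical in $\msa_p$. It belongs to $M$
because its definition uses $d$ only through finitely many integers. Since
$N\geq|s_p|$, we can extend $s_p$ to some $s_q\in R^{K+1}$ with $s_q(k)=\xi_k^*$
for $N\leq k\leq K$, where $\xi_k^*$ is given by (1).

By (2), there is $a\in\msd_q$ all of whose elements are caught by $E$. Then
$a\subseteq[\varepsilon,\delta)$, so $a<b$. By (1) and the definition of $\msd_q$,
\begin{enumerate}
\item[(5)] $o_k(a(i),\xi_k)=\chi(i)$ for all $i<n$ and $N\leq k\leq K$.
\end{enumerate}

Fix $i<n$ and $j<l$, and put $\alpha=a(i)$, $\beta=b(j)$ and $\gamma=d(i)$. Then
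$\alpha<\lambda\leq\beta<\gamma$. The three hypotheses of Lemma \ref{lem bound}
hold for the following reasons.
\begin{itemize}
\item[(i)] By (3) and (4), $F_K(\gamma)\cap\lambda=G_K\cap\lambda$ contains $E$.
So it catches $\alpha$.
\item[(ii)] By (3), the Claim and (4),
$F_N(\gamma)\cap\lambda=G_N\cap\lambda\subseteq G_K\cap\delta
\subseteq\varepsilon\subseteq\alpha$.
\item[(iii)] We have $a\equiv_K d$.
\end{itemize}
Also $\beta\in G_N\cap(\gamma+1)=F_N(\gamma)$. So $k=\ind(\alpha,\beta)$ satisfies
$N<k\leq K$.

By (4), $G_k$ has no element in $[\alpha,\delta)$. Together with (3) and
$\xi_k\leq\beta$, this gives
\[
\min(F_k(\beta)\setminus(\alpha+1))=\xi_k .
\]
Therefore $c(\alpha,\beta)=o_k(\alpha,\xi_k)=\chi(i)$ by (5).
\end{proof}

It remains to allow $\omega_1$ colors and a dependence on $j$. This is a standard
lifting argument (compare \cite{T87}, \cite{Shelah}).

\begin{proof}[Proof of Theorem \ref{main}]
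For $\beta<\omega_1$, fix distinct points $r_\beta\in2^\omega$ and surjections
$g_\beta:\omega\ra\beta+1$. Let $\langle w_m:m<\omega\rangle$ list all continuous
functions from $2^\omega$ to $\omega$. Define
\[
\pi(\alpha,\beta)=g_\beta\big(w_{c(\alpha,\beta)}(r_\beta)\big).
\]

Let $\msa\subseteq[\omega_1]^n$ and $\msb\subseteq[\omega_1]^l$ be families, and
let $h:n\times l\ra\omega_1$. After shrinking $\msb$, there are integers $m_{i,j}$
and pairwise disjoint clopen sets $V_j\subseteq2^\omega$ such that
\[
g_{b(j)}(m_{i,j})=h(i,j)\quad\text{and}\quad r_{b(j)}\in V_j
\]
for all $b\in\msb$, $i<n$ and $j<l$. For each $i<n$, choose $\chi(i)$ such that
$w_{\chi(i)}$ has constant value $m_{i,j}$ on $V_j$ for every $j<l$. If $a<b$ are
given by Proposition \ref{prop c}, then
\[
\pi(a(i),b(j))=g_{b(j)}\big(w_{\chi(i)}(r_{b(j)})\big)=g_{b(j)}(m_{i,j})=h(i,j)
\]
for all $i<n$ and $j<l$.
\end{proof}

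\section{Applications}

By identifying colors, $\PR_0(\omega_1,\omega_1,\omega)$ implies
$\PR_0(\omega_1,\kappa,\omega)$ for $2\leq\kappa\leq\omega_1$. So Theorem
\ref{main} answers Question \ref{q1}. We turn to Question \ref{q2}.

\subsection{S-spaces and L-spaces}

The passage from a strong coloring to these spaces is classical (see
\cite{Roitman}, \cite{T89}). We give it for completeness. A sequence
$\langle u_\zeta:\zeta<\omega_1\rangle$ in a space is \emph{left separated} if
there are open sets $U_\zeta\ni u_\zeta$ with $u_{\zeta'}\notin U_\zeta$ for
$\zeta'<\zeta$. It is \emph{right separated} if instead
$u_\zeta\notin U_{\zeta'}$ for $\zeta'<\zeta$. A space is hereditarily separable
iff it has no sequence of the first kind, and hereditarily Lindel\"of iff it has
none of the second kind.

\begin{proof}[Proof of Theorem \ref{spaces}]
Assume $\mathfrak{p}=\omega_1$. Then $\mathfrak{t}=\omega_1$ by \cite{Rothberger}.
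So Theorem \ref{main} gives $\pi:[\omega_1]^2\ra2$ witnessing
$\PR_0(\omega_1,2,\omega)$. Define $x_\alpha,y_\beta\in2^{\omega_1}$ by
\[
x_\alpha(\beta)=y_\beta(\alpha)=
\begin{cases}
\pi(\alpha,\beta)&\text{if }\alpha<\beta,\\
1&\text{if }\alpha=\beta,\\
0&\text{if }\alpha>\beta.
\end{cases}
\]
Consider the subspaces $X=\{x_\alpha:\alpha<\omega_1\}$ and
$Y=\{y_\beta:\beta<\omega_1\}$ of $2^{\omega_1}$. The enumeration of $X$ is right
separated and that of $Y$ is left separated. So $X$ is not Lindel\"of and $Y$ is
not separable.

Suppose $\langle u_\zeta:\zeta<\omega_1\rangle$ is a left separated sequence in a
finite power of $X$, or a right separated sequence in a finite power of $Y$. Let
$U_\zeta$ be basic open sets witnessing this. Let $D_\zeta\subseteq\omega_1$ be
the finite set consisting of the subscripts of the entries of $u_\zeta$ and the
coordinates on which $U_\zeta$ depends. Passing to a subsequence, we may assume
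the following.
\begin{itemize}
\item $D_\zeta=r\cup a_\zeta$, where the sets $a_\zeta$ have the same size, lie
above $r$, and satisfy $a_{\zeta'}<a_\zeta$ for $\zeta'<\zeta$.
\item The increasing bijection from $D_{\zeta'}$ to $D_\zeta$ preserves $\pi$. It
maps the subscript of each entry of $u_{\zeta'}$ to the subscript of the
corresponding entry of $u_\zeta$.
\end{itemize}
The sets $a_\zeta$ are non-empty because the points $u_\zeta$ are distinct.

The function $h(i,j)=x_{a_\zeta(i)}(a_\zeta(j))$ does not depend on $\zeta$. Find
$\zeta'<\zeta$ with $\pi(a_{\zeta'}(i),a_\zeta(j))=h(i,j)$ for all $i,j$.

In the case of $X$, the points $x_{a_{\zeta'}(i)}$ and $x_{a_\zeta(i)}$ agree on
$a_\zeta$ by the choice of $h$, and both vanish on $r$. So
$u_{\zeta'}\in U_\zeta$. In the case of $Y$, the points $y_{a_\zeta(j)}$ and
$y_{a_{\zeta'}(j)}$ agree on $a_{\zeta'}$ by the choice of $h$, and they agree on
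$r$ because the bijection preserves $\pi$. So $u_\zeta\in U_{\zeta'}$. Both
conclusions contradict the choice of the open sets.

Thus $X$ is a strong S-space and $Y$ is a strong L-space. The last assertion of
the theorem follows from Bell's theorem \cite{Bell} that $\mathfrak{p}>\omega_1$
implies $\MA(\sigma\text{-centered})$.
\end{proof}

\subsection{The P-ideal dichotomy}

An ideal $\mathcal{I}\supseteq[Z]^{<\omega}$ of countable subsets of a set $Z$ is
a \emph{P-ideal} if any countably many of its members are contained, modulo finite
sets, in a single member. PID \cite{T00} says that every such ideal satisfies one
of the following.
\begin{itemize}
\item There is an uncountable $A\subseteq Z$ with
$[A]^{\omega}\subseteq\mathcal{I}$.
\item $Z$ is a countable union of sets having no infinite subset in $\mathcal{I}$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{pid}]
The implication (1)$\Rightarrow$(2) is Todorcevic's theorem that, under PID and
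$\mathfrak{p}>\omega_1$, every regular hereditarily separable space is Lindel\"of
(see \cite{T11}). The implications (2)$\Rightarrow$(3) and (4)$\Rightarrow$(5) are
immediate, and (3)$\Rightarrow$(4) was shown in the proof of Theorem
\ref{spaces}. Finally, (5)$\Rightarrow$(1) follows from Theorem \ref{main} and
\cite{Rothberger}.
\end{proof}

\subsection{Suslin extensions and the weak continuum hypothesis}

\begin{cor}\label{models}
In each of the following situations, $\PR_0(\omega_1,\omega_1,\omega)$ holds and
there are a strong S-space and a strong L-space.
\begin{enumerate}
\item The universe is a generic extension by a Suslin tree.
\item $2^\omega<2^{\omega_1}$.
\end{enumerate}
\end{cor}

\begin{proof}
Every Suslin tree forces $\mathfrak{t}=\omega_1$ (see \cite{Farah}). Also,
$\mathfrak{t}>\omega_1$ implies $2^\omega=2^{\omega_1}$ \cite{Rothberger}. So
$\mathfrak{p}=\mathfrak{t}=\omega_1$ in both situations, and Theorems \ref{main}
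and \ref{spaces} apply.
\end{proof}

By (1), $\mathrm{PFA}(S)[S]$ implies $\PR_1(\omega_1,2,\omega)$. This answers the
question from \cite{Peng3} mentioned in Section 1. Part (1) also settles the
S-space problem for these models, which was studied in \cite{Yorioka}.

Eisworth, Nyikos and Shelah \cite{ENS} constructed a model of
$2^\omega<2^{\omega_1}$ with no locally compact first countable S-spaces. By (2),
their theorem cannot be extended to all S-spaces.

\section{Closing remarks}

The coloring of Theorem \ref{main} is computed in an absolute way from the tower
and the auxiliary objects that we fixed. So it keeps its property in every
$\omega_1$-preserving extension in which the tower remains unfilled. In the
terminology of \cite{Peng1}, a ccc forcing cannot do any damage to this coloring
without filling the tower.

The conclusion $\MA(\sigma\text{-centered})$ in Theorem \ref{spaces} cannot be
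improved to $\MA(\sigma\text{-}n\text{-linked})$ for any $n\geq2$, granted the
consistency of a supercompact cardinal. Chodounsk\'y and Zapletal \cite{CZ} force
PID and $\mathfrak{p}>\omega_1$ without adding random reals. Their model has no
S-spaces, and in it Martin's axiom for $\omega_1$ dense sets fails for the measure
algebra. In the hierarchy of \cite[Figure 2]{Peng1}, this leaves one restriction
undecided. A poset has \emph{precaliber $\omega_1$} if each of its uncountable
subsets contains an uncountable centered set.

\begin{question}
If $\PR_0(\omega_1,2,\omega)$ fails, or if there are no S-spaces, must
$\MA(\text{precaliber }\omega_1)$ hold?
\end{question}

\end{document}
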